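\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\h}{\mathfrak h}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

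\begin{document}

\title[Heights on determinant motives]{Heights on determinant motives of abelian varieties and the arithmetic standard conjecture of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the determinant motives of rank three of an arbitrary abelian variety over a number field. We prove that the Beilinson--Bloch height of a cycle on such a motive is, up to absolute constants, the infimum of the product of the degree and the canonical height of an effective curve representing it. This gives the sign predicted by the arithmetic standard conjecture of Hodge type, and it describes the cycles of height zero. Together with the Hodge conjecture for CM abelian varieties, it gives the predicted sign in every codimension for CM motives of Hodge level at most three. The main tool is a construction of effective curves from Vandermonde determinants. Their heights are estimated by means of a Coulomb gas in the plane.
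\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the arithmetic form of the standard conjecture of Hodge type for abelian varieties. It predicts the sign of the height of an algebraic cycle over a number field. For divisors the sign comes from Diophantine geometry, because the height is a N\'eron--Tate height. In higher codimension the height is a sum of local terms of both signs, and there is no such interpretation in general. Our main result, Theorem \ref{thm:intro}, provides one for a class of motives whose Hodge level can be three, so that their cycles cannot be reached through divisors.

The geometric conjecture is due to Grothendieck. Its arithmetic form was proposed by Beilinson \cite{Bei}, for the pairing that he and Bloch \cite{Blo} introduced, and it was extended by Gillet--Soul\'e \cite{GS94}. See \cite{Zh20} for the relations between these conjectures. Let $A$ be an abelian variety of dimension $g$ over $\Qbar$, with a symmetric ample class $L$.

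\begin{conj}[Beilinson]\label{conj}
Let $2n-1\leqslant g$, and let $\alpha\in\CH^n(A)$ be homologically trivial with $L^{g-2n+2}\alpha=0$. Then
\[(-1)^n\la\alpha,L^{g-2n+1}\alpha\ra\geqslant0,\]
and equality holds only for $\alpha=0$.
\end{conj}

For abelian varieties in positive characteristic, Grothendieck's conjecture was proved by Milne \cite{Mil} for Lefschetz classes, by Ancona \cite{Anc} for fourfolds, and by Agugliaro \cite{Agu} for powers of threefolds. The recent preprint \cite{OAI} proves the Hodge conjecture for CM abelian varieties, which by \cite{Mil} gives it for all abelian varieties. These arguments do not apply to heights over number fields. There, the case of divisors goes back to N\'eron and Tate, Faltings \cite{Fal}, Hriljac \cite{Hri} and Moriwaki \cite{Mor}. K\"unnemann constructed the pairing for all abelian varieties \cite{Kun98,Kun01}, and studied the conjectures of Lefschetz type \cite{Kun94}. In higher codimension, Zhang \cite{Zh10} computed the height of the Gross--Schoen cycle, and Gao--Zhang \cite{GZ} proved a generic positivity theorem for it on the moduli space of curves. Gu \cite{Gu} studies the heights of generalized Ceresa cycles.

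\subsection{Main results}
A \emph{unitary block} of $(A,L)$ is an element $J\in\End(A)\otimes\bR$ which is skew for the Rosati involution, satisfies $J^3=-J$, and has rank $6$ on $H^1(A,\bR)$. Let $V$ be its $i$-eigenspace in $H^1(A,\bC)$. The plane $\bigwedge^3V\oplus\bigwedge^3\overline V$ is the realization of a motive with real coefficients, which we call the \emph{determinant motive} of $J$. Its cycles of codimension two form a subspace $\CH^2(A)_J$ of primitive, homologically trivial classes.

To $\alpha\in\CH^2(A)_J$ corresponds a $1$-cycle $z$, which is a fixed positive multiple of $L^{g-3}\alpha$. We put
\[\mu(z)=\inf_W\ \deg_J(W)\cdot\hat h_J(W).\]
Here $W$ runs over the effective real $1$-cycles whose component on the determinant motive is $z$, and $\deg_J$ and $\hat h_J$ are the degree and the canonical height for the nef class $J^*L$. The precise definitions are in Section \ref{sec:blocks}.

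\begin{theorem}\label{thm:intro}
For every polarized abelian variety over $\Qbar$, every unitary block $J$ and every $\alpha\in\CH^2(A)_J$,
\[10^{-3}\,\mu(z)\ \leqslant\ \la\alpha,z\ra\ \leqslant\ 16\,\mu(z).\]
In particular the inequality of Conjecture \ref{conj} holds for $\alpha$, with equality if and only if $\mu(z)=0$.
\end{theorem}

The constants do not depend on $A$, on its dimension or on a field of definition. We assume neither complex multiplication nor good reduction. The basic examples are the abelian varieties parametrized by Picard modular surfaces over arbitrary CM fields.

\begin{cor}\label{cor:intro-weil}
Let $F\subset\End(A)\otimes\bQ$ be a CM field which is stable under the Rosati involution, with $\dim_FH^1(A,\bQ)=3$. Then the inequality of Conjecture \ref{conj} holds on the Weil motive, whose realization is $\bigwedge^3_FH^1(A,\bQ)$.
\end{cor}

Recall that the level of a Hodge structure is the largest value of $|p-q|$ among its types $(p,q)$. The next corollary is the only statement of the paper which uses \cite{OAI}.

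\begin{cor}\label{cor:intro-level}
Let $A$ be of CM type, and let $n$ be arbitrary. The inequality of Conjecture \ref{conj} holds on every summand of the primitive motive $\mathfrak P^{2n-1}(A)$ whose Hodge level is at most three.
\end{cor}

We do not prove Conjecture \ref{conj} in full. The method is confined to rank three, for a reason explained in Remark \ref{rem:limit}. We also do not prove that a nonzero cycle has nonzero height. On determinant motives, Theorem \ref{thm:intro} shows that this is equivalent to a lower bound for canonical heights of curves.

\subsection{Tools and idea of the proof of Theorem \ref{thm:intro}}
We first write $\la\alpha,z\ra$ as a canonical height on $A\times A$ (Proposition \ref{prop:comparison}). This is close to Zhang's triple product formula for the Gross--Schoen cycle \cite{Zh10}. It gives $|\la\alpha,z\ra|\leqslant16\mu(z)$ at once, but it says nothing about the sign.

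For the lower bound, we start from any effective curve $W$ carrying $z$ and improve it. We place copies of $W$ and of an auxiliary surface at points of an $N\times N$ square in $\bZ[i]$. We cut their product by nef classes built from the Vandermonde matrix of these points, with $i$ acting through $J$, and we project the result to $A$. By a K\"unneth formula (Proposition \ref{prop:kunneth}), the height of the new curve has one term for each point and one term for each pair of points. The height of $W$ occurs only in the first kind of term, with total weight $O(N^2)$. The second kind involves only $\la\alpha,z\ra$, with weight at most a constant times $|x-y|^{-4/3}$. Since $4/3<2$, the pairs dominate, and the height of $W$ disappears as $N\to\infty$.

The coefficients in this formula are partition functions of a Coulomb gas. We bound them by the sine-Gordon representation, following Fr\"ohlich \cite{Fro}. The shape of the construction also comes from physics. Products of Slater determinants with prescribed occupation numbers appear in the work of Haldane and Shastry \cite{Hal,Sha}. The slow decay of correlations after a singular change of phase is the phenomenon found by Girvin--MacDonald \cite{GM}.

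\subsection{Organization}
Section \ref{sec:conv} fixes conventions and states the results that we quote. Section \ref{sec:heights} contains general facts on canonical heights, and Section \ref{sec:blocks} defines determinant motives. In Section \ref{sec:main} we restate the main theorem and derive the corollaries. The Coulomb gas is estimated in Section \ref{sec:gas}, and the K\"unneth formula is proved in Section \ref{sec:kunneth}. The proof of the main theorem occupies Section \ref{sec:proof}.

\section{Conventions}\label{sec:conv}

\subsection{Cycles and motives}
Varieties are defined over $\Qbar\subset\bC$, and cohomology is Betti cohomology. Cycles, Chow groups and N\'eron--Severi groups have real coefficients. We extend scalars to $\bC$ without comment. We identify $\NS(A)$ with the space of symmetric classes in $\CH^1(A)$.

By \cite{Bea}, $\CH_k(A)$ is the direct sum of the subspaces on which $[m]_*$ acts by $m^j$ for all $m$. We say that the elements of such a subspace have \emph{weight} $j$. The class $L^{g-k}$ has weight $2k$. We write $\h^j(A)$ for the Chow--K\"unneth summands of $A$, and $\mathfrak P^j(A)$ for their primitive parts \cite{Kun93}. If $M$ is a summand of $\h^{2n-1}(A)$, the cycles on $M$ are the elements of $\Hom(\mathbf 1,M(n))\subset\CH^n(A)$.

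\subsection{Distinguished cycles}\label{conv:dist}
O'Sullivan \cite{OS} constructs a subalgebra of the Chow ring of each abelian variety, whose elements we call \emph{distinguished}. These subalgebras contain the symmetric divisor classes, they are stable under pullback and pushforward by homomorphisms, and they inject into cohomology. An identity between distinguished correspondences can therefore be checked in cohomology.

\subsection{The Beilinson--Bloch pairing}\label{conv:bb}
We use the following results of K\"unnemann \cite{Kun98,Kun01}. Over a large enough number field, $A$ has a regular projective model $\mathcal A$ on which a given homologically trivial class $y$ has an arithmetic lift $\hat y$ with zero curvature, orthogonal to all vertical cycles. For a homologically trivial cycle $Z$ with $\dim Z=\operatorname{codim}y-1$, the number $\la y,[Z]\ra$ is the height $(\hat y\mid Z)$ of the closure of $Z$, in the sense of \cite[\S2.3]{BGS}. All heights are divided by the degree of the number field. The pairing is symmetric and independent of the choices. It satisfies $\la\Gamma_*y,z\ra=\la y,\Gamma^t_*z\ra$ for correspondences $\Gamma$ between abelian varieties.

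\subsection{Canonical heights}
A rigidified symmetric line bundle on an abelian variety $B$ has a canonical adelic metric, which is semipositive if the bundle is ample \cite{Zh95}. For a cycle $Z$ of dimension $d$ on $B$, adelic intersection theory gives a linear form
\[Q\longmapsto h(Z;Q)\qquad\text{on }\Sym^{d+1}\NS(B).\]
We set $h(Z;Q)=0$ if $Q$ lies in another symmetric power. The following properties are standard \cite{Zh95,CLT}.
\begin{itemize}
\item[(H1)] We have $h(f_*Z;Q)=h(Z;f^*Q)$ for a homomorphism $f$. Hence $h(B;Q)=0$, and $h(Z;Q)$ is invariant under translation of $Z$ by torsion points.
\item[(H2)] If $Z$ is effective and $Q$ is a product of nef classes, then $h(Z;Q)\geqslant0$.
\item[(H3)] If $Q$ and $Q'$ come from the two factors of $B\times B'$, then
\[h(Z\times Z';QQ')=h(Z;Q)\deg(Z'\cdot Q')+\deg(Z\cdot Q)\,h(Z';Q').\]
\item[(H4)] Let $Y\subset B$ be a subvariety, $M$ a symmetric ample line bundle, and $s$ a nonzero section of $M|_Y$. Let $c(s)$ be the normalized sum over all places of $\log\sup\|s\|$. For every product $Q$ of nef classes,
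\[h(\operatorname{div}s;Q)\leqslant h(Y;QM)+c(s)\deg(Y\cdot Q).\]
\end{itemize}
On a product $\prod_xB_x$, we say that $Q$ has \emph{multidegree} $(j_x)$ if $(\prod[m_x])^*Q=\prod m_x^{j_x}\cdot Q$ for all integers $m_x$. Every $Q$ is a sum of such elements.

\section{Algebraic cycles and heights}\label{sec:heights}

\subsection{Canonical heights of cycles}
Canonical heights are not invariant under rational equivalence. The first two lemmas show that they behave like intersection numbers in the situations that we need.

\begin{lemma}\label{lem:vanish}
Let $Q_0$ be a product of nef classes on $B$ which vanishes in cohomology. Then $h(Z;Q_0Q)=0$ for all $Z$ and $Q$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is a subvariety and that $Q$ is a product of ample classes. We use descending induction on $\dim Z$. The case $Z=B$ is in (H1). Otherwise $Z$ is a component of $\operatorname{div}s$ for some $Y$, $M$, $s$ as in (H4). By (H2), (H4) and induction,
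\[0\leqslant h(Z;Q_0Q)\leqslant h(\operatorname{div}s;Q_0Q)\leqslant h(Y;Q_0QM)=0.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:bidegree}
Let $Z$ and $Z'$ be cycles of dimensions $k$ and $k'$ on $B$ and $B'$. Let $Q\in\Sym^{k+k'+1}\NS(B\times B')$ have bidegree $(j,j')$.
\begin{enumerate}
\item If $j<2k$, then $h(Z\times Z';Q)=0$.
\item If $j\leqslant2k+1$, then $h(Z\times Z';Q)$ depends on $Z$ only through the component of weight $j$ of $[Z]\in\CH_k(B)$.
\item If $j=2k$ and $[Z]=M^{\dim B-k}$ with $M$ symmetric ample, then
\[h(Z\times Z';Q)=h(B\times Z';QM^{\dim B-k}).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $j+j'=2k+2k'+2$. We may assume that $Z'$ is a subvariety. Fix symmetric ample classes $H$ and $H'$ on $B$ and $B'$.

Consider a linear form $e$ on $\Sym^{k+k'+1}\NS(B\times B')$ which is nonnegative on products of nef classes. Suppose that it vanishes on the monomials $H^aH'^b$ with $b>r$. We claim that it vanishes in all bidegrees with $j'>2r$. Indeed, if $Q_0$ is a product of nef classes, then monotonicity in each factor gives
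\[0\leqslant e\big((1\times[m])^*Q_0\big)\leqslant C\,e\big((H+m^2H')^{k+k'+1}\big)=O(m^{2r}).\]
The second member is a polynomial in $m$. Its coefficient of $m^{j'}$ is the value of $e$ on the corresponding component of $Q_0$. Such products $Q_0$ span the whole space, so the claim follows.

For (1), take $Z$ effective and $e=h(Z\times Z';\cdot)$. By (H2) and (H3), the claim applies with $r=k'+1$.

Now let $Y\subset B$ have dimension $k+1$, and let $M$ and $s$ be as in (H4). Put
\[e(Q)=h(Y\times Z';QM)+c(s)\deg((Y\times Z')\cdot Q)-h(\operatorname{div}s\times Z';Q).\]
By (H4) and (H3), the claim applies with $r=k'$. The degree term vanishes for $j'>2k'$. Hence
\begin{equation}\label{eq:cut}
h(\operatorname{div}s\times Z';Q)=h(Y\times Z';QM)\qquad\text{if }j'>2k'.
\end{equation}
Every rational function on $Y$ is a quotient of two sections of a suitable $M$. So in case (2) the height depends only on $[Z]$. By (H1), it is multiplied by $m^j$ when $Z$ is replaced by $[m]_*Z$, which proves (2). For (3), represent $[Z]$ by a multiple of a complete intersection, and apply \eqref{eq:cut} repeatedly.
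\end{proof}

\begin{lemma}\label{lem:cutting}
Let $R$ be an effective cycle of dimension $d$ on $B$. Let $M_1,\dots,M_{d-1}$ be ample real classes, $M_0$ a nef class, and $\varepsilon>0$. There is an effective $1$-cycle $Y$ of class $[R]\cdot M_1\cdots M_{d-1}$ such that
\[h(Y;M_0^2)\leqslant h(R;M_1\cdots M_{d-1}M_0^2)+\varepsilon.\]
\end{lemma}
\begin{proof}
We cut by one class at a time. By linearity we may assume that $R$ is a subvariety and that $M_1$ is very ample. Fix a basis of sections of $M_1$. For each $m$, one of them, say $s$, is such that $[m]^*s$ does not vanish on $R$. The numbers $c([m]^*s|_R)$ are bounded above independently of $m$, because the metric is canonical. So for the cycle $m^{-2}\operatorname{div}([m]^*s|_R)$, whose class is $[R]\cdot M_1$, the error term in (H4) is at most $O(m^{-2})$.
\end{proof}

\subsection{Comparison with the Beilinson--Bloch pairing}

\begin{prop}\label{prop:comparison}
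Let $Z$ and $Z'$ be $1$-cycles on $A$, and let $z'$ be the component of weight $3$ of $[Z']$. Let $Q\in\Sym^3\NS(A\times A)$ have bidegree $(3,3)$. Then
\[h(Z\times Z';Q)=\la Q_*[Z],z'\ra.\]
\end{prop}
\begin{proof}
The classes $y=Q_*[Z]\in\CH^2(A)$ and $z'$ are homologically trivial for reasons of degree. By Lemma \ref{lem:bidegree}(2) we may assume that $[Z']=z'$. By linearity we may assume that $Z$ is the image of a smooth curve $C\to A$, and that $Q=M_1M_2M_3$ is a product of line bundles. Let $\mathcal A$ and $\hat y$ be as in \S\ref{conv:bb}.

Choose a projective model of $C\times A$ over $\mathcal A$ on which the $M_l$ extend. By flattening \cite{RG} and by \cite[Theorem 8.2]{dJ}, after extending the number field there is an alteration $f:\mathcal A'\to\mathcal A$ with the following properties. The scheme $\mathcal A'$ is regular and projective, the components of its fibres are smooth, and the strict transform $p:\mathcal C\to\mathcal A'$ of the chosen model is flat. The generic fibre of $\mathcal C$ is $C\times A'$. Give the $M_l$ their canonical archimedean metrics, and put
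\[\hat y_1=p_*\big(\hat c_1(M_1)\hat c_1(M_2)\hat c_1(M_3)\big).\]
For these operations on a model which is not regular, see \cite[\S2]{GS92}.

Fix an ample line bundle $H$ on $\mathcal A'$, and let $Y\subset A'$ be a curve. Since $p$ is flat, the projection formula identifies $(\hat y_1\mid Y)$ with the height of $C\times Y$ computed on $\mathcal C$. The model metrics and the canonical metrics differ by bounded functions, which vanish at almost all places. Therefore
\[(\hat y_1\mid Y)=h(Z\times f_*Y;Q)+O(H\cdot Y).\]

The class $\hat y_1-f^*\hat y$ vanishes in $\CH^2(A')$. It is thus the sum of the class of a smooth form and of divisor classes on finitely many components $D$ of the fibres. The integral of the form over $Y$ is $O(H\cdot Y)$. Each $D$ meets the closure of $Y$ in an effective $1$-cycle of degree $O(H\cdot Y)$, so the divisor classes also contribute $O(H\cdot Y)$. We obtain
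\[(\hat y\mid f_*Y)=h(Z\times f_*Y;Q)+O(H\cdot Y).\]

Since $f^*L$ is big, $af^*L-H$ is equivalent to an effective divisor for some $a$. Choose a dense open subset $U\subset A$ over which $f$ is finite flat and whose preimage avoids this divisor. Let $Y_0\subset A$ be a curve meeting $U$, and let $Y$ be the closure of $f^*(Y_0\cap U)$. Then $f_*Y=(\deg f)Y_0$ and $H\cdot Y\leqslant a(\deg f)L\cdot Y_0$. Hence
\[(\hat y\mid Y_0)=h(Z\times Y_0;Q)+O(L\cdot Y_0).\]
Apply this to the components of $[m]_*Z'$, after a translation by a torsion point which makes them all meet $U$. The translation changes neither the Chow class nor the canonical height. We get
\[m^3\la y,z'\ra=m^3h(Z\times Z';Q)+O(m^2),\]
and we let $m$ tend to infinity.
\end{proof}

\section{Unitary blocks and determinant motives}\label{sec:blocks}

\subsection{Unitary blocks}
Fix $(A,L)$, with Rosati involution $\dagger$.

\begin{definition}
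A \emph{unitary block} is an element $J\in\End(A)\otimes\bR$ such that $J^\dagger=-J$ and $J^3=-J$, and which has rank $6$ on $H^1(A,\bR)$.
\end{definition}

The element $e=-J^2$ is a symmetric idempotent. We have $L=\Theta+L'$, where $\Theta=e^*L=J^*L$ and $L'=(1-e)^*L$ are nef. Write $H^1(A,\bC)=V\oplus\overline V\oplus V'$, where $J^*$ acts by $i$, $-i$ and $0$. Then $L'$ is a nondegenerate element of $\bigwedge^2V'$, and $\Theta$ is a nondegenerate element of $V\otimes\overline V$. Choose bases $p^1,p^2,p^3$ of $V$ and $q^1,q^2,q^3$ of $\overline V$ such that
\[\Theta=\xi^1+\xi^2+\xi^3,\qquad\xi^a=p^aq^a.\]
For $I\subset\{1,2,3\}$ put $\xi^I=\prod_{a\in I}\xi^a$. With $\chi=L^g/g!$, define
\[\omega=\frac{L'^{\,g-3}}{(g-3)!\,\chi},\qquad\ell_k=\frac{L^{g-k}}{(g-k)!\,\chi}\quad(k=1,2).\]
Then $\int_A\xi^1\xi^2\xi^3\omega=1$, and $\int_A\xi^I\ell_k=1$ when $|I|=k$. The other monomials in the $p^a$ and $q^a$ have integral zero against $\omega$ and $\ell_k$.

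Let $X$ be a finite set. On $A^X$, a subscript $x$ denotes pullback from the factor indexed by $x$. For $v\in\bC^X$, the pullback of $L$ by $\sum_x(\operatorname{Re}v_x\cdot e+\operatorname{Im}v_x\cdot J)\circ\pr_x$ is the \emph{nef} class
\[\Theta(v)=\sum_{a=1}^3\Big(\sum_xv_xp^a_x\Big)\Big(\sum_y\overline{v_y}\,q^a_y\Big)=\sum_{x,y}v_x\overline{v_y}\,\Theta_{xy},\qquad\Theta_{xy}=\sum_ap^a_xq^a_y.\]
In particular $\Theta_{xy}\in\NS(A^X)\otimes\bC$. Let $\mathcal S_X\subset\Sym\,\NS(A^X)\otimes\bC$ be the polynomial algebra on the $\Theta_{xy}$. Let $\Lambda_X$ be the exterior algebra on the $p_x^a$ and $q_x^a$. The group $\GL_3$ acts on $\Lambda_X$, by the standard representation on the $p^a_x$ and by its dual on the $q^a_x$.

\begin{lemma}\label{lem:invariants}
The cycle class maps $\mathcal S_X$ onto $\Lambda_X^{\GL_3}$. If $Q$ is in the kernel, then $h(Z;QQ')=0$ for every cycle $Z$ on $A^X$ and every $Q'\in\Sym\,\NS(A^X)$.
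\end{lemma}
\begin{proof}
Surjectivity is the first fundamental theorem of invariant theory. Let $U$ and $U'$ be two copies of $\bC^X$. The two Cauchy formulas give multiplicity free decompositions under $\GL(U)\times\GL(U')$:
\[\mathcal S_X=\bigoplus_\nu S_\nu U\otimes S_\nu U',\qquad\Lambda_X^{\GL_3}=\bigoplus_{\nu_1\leqslant3}S_\nu U\otimes S_\nu U'.\]
So the kernel is the sum of the terms with $\nu_1\geqslant4$. By \cite[Theorem 4.1]{DEP}, the ideal generated by the term indexed by a partition is the sum of the terms indexed by the partitions containing it. The kernel is therefore generated by $\Sym^4U\otimes\Sym^4U'$. This space is spanned by the $\Theta(v)^4$, and Lemma \ref{lem:vanish} applies to them.
\end{proof}

\subsection{Determinant motives}
For $x\neq y$ put
\[T_{xy}=\tfrac16\Theta_{xy}^3,\qquad\text{with cohomology class }\prod_ap^a_xq^a_y.\]
On $A\times A$, the class $T=T_{12}+T_{21}$ is real, distinguished, and equal to its transpose. Put $P=p^1p^2p^3$ and $P'=q^1q^2q^3$. Since $p^a_1p^a_2q^a_1=-\xi^a_1p^a_2$ and $q^a_1p^a_1q^a_2=-\xi^a_1q^a_2$, we have
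\[T_*(P\omega)=-P,\qquad T_*(P'\omega)=-P'.\]
Moreover $T_*$ kills the other monomials in the $p^a$, the $q^a$ and a basis of $V'$. By \S\ref{conv:dist}, the correspondences
\[\Pi_J=-T\cdot\omega_1,\qquad\pi_J=-T\cdot\omega_2\]
are projectors, and each is the transpose of the other. In cohomology, $\Pi_J$ projects onto the span of $P$ and $P'$, and $\pi_J$ projects onto the span of $P\omega$ and $P'\omega$.

\begin{definition}
The \emph{determinant motive} of $J$ is the image of $\Pi_J$. We put $\CH^2(A)_J=\Pi_J\CH^2(A)$ and $\CH_1(A)_J=\pi_J\CH_1(A)$.
\end{definition}

Multiplication by $\omega$ is a bijection $\CH^2(A)_J\to\CH_1(A)_J$, with inverse $-T_*$. The elements of $\CH_1(A)_J$ have weight $3$. For $\alpha\in\CH^2(A)_J$ we have
\[L^{g-3}\alpha=(g-3)!\,\chi\cdot\omega\alpha,\qquad L^{g-2}\alpha=0.\]
All these statements come from identities of distinguished correspondences.

\begin{definition}
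For a $1$-cycle $W$, put $\deg_JW=\deg(W\cdot\Theta)$ and $\hat h_J(W)=h(W;\Theta^2)$. For $z\in\CH_1(A)_J$, put
\[\mu(z)=\inf\big\{\deg_JW\cdot\hat h_J(W)\ \big|\ W\text{ effective},\ \pi_J[W]=z\big\}.\]
\end{definition}

Every curve on $A$ is a component of a complete intersection of multiples of $L$. So $z+c\ell_1$ is the class of an effective cycle when $c$ is large. As $\pi_J\ell_1=0$, the set above is not empty. We have $\mu(z)\geqslant0$ by (H2), and $\mu(cz)=c^2\mu(z)$ for all $c\in\bR$. For $c=-1$, this follows by applying $[-1]_*$.

\section{Main results}\label{sec:main}

We restate Theorem \ref{thm:intro}, and we deduce the two corollaries from it. Its proof is postponed to Section \ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $J$ be a unitary block of $(A,L)$, let $\alpha\in\CH^2(A)_J$, and let $z=\omega\alpha$. Then
\[10^{-3}\mu(z)\leqslant\la\alpha,z\ra\leqslant16\,\mu(z).\]
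\end{theorem}

\begin{proof}[Proof of Corollary \ref{cor:intro-weil}]
The algebra $F\otimes\bR$ is a product of copies of $\bC$, on which $\dagger$ is complex conjugation. The element $i$ of each copy is a unitary block. The corresponding projectors $\Pi_J$ are orthogonal, and their sum is the projector onto the Weil motive. For two different blocks we have $\Pi_J^t\circ L^{g-3}\circ\Pi_{J'}=0$, as one sees in cohomology. So the spaces $\CH^2(A)_J$ are orthogonal for $\la\cdot,L^{g-3}\cdot\ra$, and Theorem \ref{thm:main} applies to each of them.
\end{proof}

For the second corollary, we transport positivity from one polarization of a motive to another. The argument is in the spirit of the comparison of quadratic forms in \cite[\S6]{Agu}.

\begin{lemma}\label{lem:transport}
Let $M$ be a summand of $\mathfrak P^{2n-1}(A)$. Suppose that $M(n-2)$ is isomorphic to a summand of $\mathfrak T=\h^1(B)^{\otimes3}$, with $B$ of CM type. Then the inequality of Conjecture \ref{conj} holds on $M$.
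\end{lemma}
\begin{proof}
Let $b=\dim B$. Choose a polarization of $B$ whose Rosati involution preserves a CM algebra of degree $2b$. This gives skew elements $J_1,\dots,J_b\in\End(B)\otimes\bR$ of rank $2$. Let $H$ be the product polarization of $B^3$. The motive $\mathfrak T\subset\mathfrak P^3(B^3)$ is the orthogonal sum of the determinant motives of the blocks $(J_a,\pm J_{a'},\pm J_{a''})$. As in the previous proof, the form
\[(\beta,\beta')=\la\beta,H^{3b-3}\beta'\ra\]
is positive semidefinite on the cycles on $\mathfrak T$.

The morphism $H^{3b-3}$ identifies $\mathfrak T$ with a twist of its dual. Let $*$ be the resulting involution of $\End(\mathfrak T)$. Then $(w\beta,\beta')=(\beta,w^*\beta')$, so $\End(\mathfrak T)$ acts on the quotient of the space of cycles by the radical of the form. The ideal $\mathfrak N$ of homologically trivial endomorphisms is nilpotent \cite{Kim} and stable under $*$. For $\nu\in\mathfrak N$, the operator $\nu^*\nu$ is self-adjoint and nilpotent. Hence $\nu$ acts by zero on this quotient.

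Let $\iota:M(n-2)\to\mathfrak T$ be a split embedding, with retraction $r$. Define $u\in\End(\mathfrak T)$ by
\[H^{3b-3}\circ u=(-1)^n\,r^t\circ L^{g-2n+1}\circ r.\]
By the Hodge--Riemann relations on $A$ and $B^3$, the realization of $u$ is self-adjoint and nonnegative for the Hodge scalar product. Its nonnegative square root is a real polynomial in it. So $u\equiv w^*w\pmod{\mathfrak N}$ for some $w\in\End(\mathfrak T)$. For a cycle $\alpha$ on $M$, we conclude that
\[(-1)^n\la\alpha,L^{g-2n+1}\alpha\ra=(\iota\alpha,u\iota\alpha)=(w\iota\alpha,w\iota\alpha)\geqslant0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro-level}]
Let $M$ be such a summand, with rational coefficients. The realization $H_M$ of $M(n-2)$ is an effective Hodge structure of weight $3$ and of CM type. Let $F$ be a Galois CM field which splits its Mumford--Tate torus. Then $H_M\otimes_\bQ F$ is a sum of Hodge structures of rank one over $F$. Each of them is described by a function $\varphi:\Hom(F,\bC)\to\{0,1,2,3\}$ with $\varphi(\sigma)+\varphi(\overline\sigma)=3$. Such a function is the sum of the indicator functions of three CM types. Hence $H_M$ is a summand of $H^1(B,\bQ)^{\otimes3}$ for some $B$ of CM type.

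By \cite[Theorem 1.1]{OAI}, every Hodge class on a CM abelian variety is algebraic. So the inclusion of $H_M$ and a retraction are induced by correspondences, which may be taken over $\Qbar$. Their composite on $M(n-2)$ is homologically the identity, so it is invertible by \cite{Kim}. Lemma \ref{lem:transport} now applies.
\end{proof}

\section{A Coulomb gas on the square lattice}\label{sec:gas}

For $I\subset\{1,2,3\}$, define the \emph{charge} $\lambda(I)=\mathbf 1_I-\frac{|I|}3(1,1,1)\in\bR^3$. Then
\[\lambda(I)\cdot\lambda(I')=|I\cap I'|-\tfrac13|I||I'|.\]
The subsets with one or two elements give a set $\Phi=-\Phi$ of six distinct charges, each of square length $2/3$. The other two subsets have charge $0$.

Fix $N\geqslant1$, and put $\Omega=\{a+bi\mid a,b\in\bZ,\ 1\leqslant a,b\leqslant N\}\subset\bC$ and $t=1/20$. A \emph{configuration} is a map $\lambda:\Omega\to\Phi\cup\{0\}$. We write $|\lambda|$ for the size of its support, and we put
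\[E(\lambda)=\prod_{\{x,y\}}|x-y|^{2\lambda_x\cdot\lambda_y},\qquad\Xi_\kappa=\sum_{\sum_x\lambda_x=\kappa}t^{|\lambda|}E(\lambda).\]
Products indexed by $\{x,y\}$ run over unordered pairs of distinct points. Let $\Xi_0^x$ be the part of the sum $\Xi_0$ in which $\lambda_x=0$.

\begin{prop}\label{prop:gas}
We have $\Xi_\kappa\leqslant(2N)^{2/3}\,\Xi_0$ for $\kappa\in\Phi$, and $\Xi_0^x\geqslant\frac23\Xi_0>0$ for $x\in\Omega$.
\end{prop}
\begin{proof}
Let $\sigma_x$ be the uniform probability measure on the circle of radius $1/2$ around $x$. Let $\sigma$ be the one on the circle of radius $2N$ around $0$. Logarithmic energy is nonnegative on measures of total mass zero, so the matrix
\[G_{xy}=-\iint\log|u-v|\;d(\sigma_x-\sigma)(u)\,d(\sigma_y-\sigma)(v)\]
is positive semidefinite. By the mean value property, $G_{xy}=\log2N-\log|x-y|$ for $x\neq y$, and $G_{xx}=\log2N+\log2$.

Let $(\phi_x)_{x\in\Omega}$ be centered Gaussian vectors in $\bR^3$ with covariance $2G\otimes\mathrm{id}$. For a configuration of total charge $\kappa$,
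\[\mathbb E\,\exp\Big(i\sum_x\lambda_x\cdot\phi_x\Big)=\exp\Big(-\sum_{x,y}G_{xy}\,\lambda_x\cdot\lambda_y\Big)=E(\lambda)\,2^{-2|\lambda|/3}\,(2N)^{-\kappa\cdot\kappa}.\]
Let $\theta$ be independent of $\phi$ and uniform on $(\bR/6\pi\bZ)^3$. Averaging over $\theta$ selects the total charge. We obtain
\[\Xi_\kappa=(2N)^{\kappa\cdot\kappa}\ \mathbb E\Big[e^{-i\kappa\cdot\theta}\prod_{x\in\Omega}F(\phi_x+\theta)\Big],\qquad F(\psi)=1+2^{2/3}t\sum_{\lambda\in\Phi}e^{i\lambda\cdot\psi}.\]
The function $F$ is real because $\Phi=-\Phi$, and $\frac12\leqslant F\leqslant\frac32$ by the choice of $t$. Its positivity gives the first inequality. The sum $\Xi_0^x$ is given by the formula for $\Xi_0$ with the factor indexed by $x$ omitted. So the bound $F\leqslant\frac32$ gives the second inequality.
\end{proof}

\section{Decomposition of heights on products}\label{sec:kunneth}

Fix a unitary block $J$, a class $\alpha\in\CH^2(A)_J$, and $z=\omega\alpha$. Assume that we are given effective cycles $W_1$ and $W_2$ on $A$, of dimensions $1$ and $2$, with
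\begin{equation}\label{eq:W}
[W_1]=\ell_1+z,\qquad[W_2]=\ell_2.
\end{equation}
Put
\[u_k=\frac{h(W_k;\Theta^{k+1})}{(k+1)!\binom3{k+1}}\geqslant0,\qquad\tau=-\tfrac12\la\alpha,z\ra.\]

Let $X$ be a nonempty finite set, with numbers $k_x\in\{1,2\}$ for $x\in X$. Let $X^+=X\sqcup\{\infty\}$, and put $k_\infty=3$. On $A^{X^+}$, consider the effective cycle
\[R=\prod_{x\in X}W_{k_x}\times A.\]
A \emph{colouring} is a family $I=(I_x)_{x\in X^+}$ of subsets of $\{1,2,3\}$. We write $\xi^I=\prod_x\xi_x^{I_x}$. For $Q\in\mathcal S_{X^+}$ and a monomial $m$ of $\Lambda_{X^+}$, we write $Q[m]$ for the coefficient of $m$ in the cohomology class of $Q$.

\begin{prop}\label{prop:kunneth}
Let $Q\in\mathcal S_{X^+}$ be homogeneous of degree $1+\sum_{x\in X^+}k_x$. Then
\[h(R;Q\omega_\infty)=\sum_{x\in X}u_{k_x}\sum_IQ[\xi^I]\ +\ \tau\sum_{\substack{x\neq y\\k_x=k_y=1}}\ \sum_IQ[T_{xy}\xi^I].\]
In the first inner sum $|I_x|=k_x+1$, and in the second one $I_x=I_y=\emptyset$. In both, $|I_w|=k_w$ at all the other points $w\in X^+$. The pairs $(x,y)$ are ordered.
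\end{prop}
\begin{proof}
We may assume that $Q$ has a multidegree $(2k_x+\epsilon_x)_{x\in X^+}$, so that $\sum\epsilon_x=2$. If some $\epsilon_x$ is negative, both sides vanish by Lemma \ref{lem:bidegree}(1). If $\epsilon_\infty>0$, then $Q$ is zero in cohomology, and both sides vanish by Lemma \ref{lem:invariants}. So we may assume that all $\epsilon_x$ are nonnegative and that $\epsilon_\infty=0$.

\emph{Removing the points with $\epsilon_x=0$.} We start with $\infty$. By Lemma \ref{lem:invariants} we may replace $Q$ by $\frac16\Theta_{\infty\infty}^3Q'$, where $Q'\in\mathcal S_X$ represents the coefficient of $\xi^1_\infty\xi^2_\infty\xi^3_\infty$. By (H3), the left side becomes $h(\prod_xW_{k_x};Q')$.

Now let $x\in X$ have $\epsilon_x=0$. Put $k=k_x$, and let $R'$ be the product of the other remaining factors. The component of weight $2k$ of $[W_k]$ is $\ell_k$. So Lemma \ref{lem:bidegree}(2) and (3) give
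\[h(W_k\times R';Q')=h(A\times R';Q'\ell_{k,x}).\]
Expand $\ell_k$ using $L=\Theta+L'$. The terms containing $L'^{\,g-2}$ contribute zero by Lemma \ref{lem:vanish}. Those containing $\Theta^{4-k}$ contribute zero by Lemma \ref{lem:invariants}. The remaining term is $\Theta^{3-k}\omega/(3-k)!$. Arguing as for $\infty$, we obtain $h(R';Q'')$, where $Q''$ represents the sum of the coefficients of the $\xi_x^{I_x}$ with $|I_x|=k$ in $Q'$. After removing all such points, two cases are left.

\emph{One point with $\epsilon_x=2$.} The remaining invariant is a multiple of $\Theta^{k_x+1}$. By the definition of $u_{k_x}$, its height on $W_{k_x}$ is $u_{k_x}$ times the sum of its coefficients.

\emph{Two points with $\epsilon_x=\epsilon_y=1$.} If $k_x=2$ or $k_y=2$, the height vanishes by Lemma \ref{lem:bidegree}(2), since $\ell_2$ has weight $4$. Suppose that $k_x=k_y=1$, and call $Q''$ the remaining invariant. By Lemma \ref{lem:bidegree}(2) and Proposition \ref{prop:comparison}, the height is $\la Q''_*z,z\ra$. Write
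\[Q''=aT_{xy}+bT_{yx}+Q''',\qquad Q'''[T_{xy}]=Q'''[T_{yx}]=0.\]
By invariance under the centre of $\GL_3$, no monomial of $Q'''$ contains $P_x$ or $P'_x$. Hence $Q'''\circ\pi_J=0$, and so $Q'''_*z=0$. The classes $T_{xy}$ and $T_{yx}$ are transposes of each other, so they give the same value. The sum of the two values is $\la T_*z,z\ra=2\tau$. The height is therefore $(a+b)\tau$, as required.
\end{proof}

\section{Application to positivity of heights}\label{sec:proof}

Theorem \ref{thm:main} follows from two estimates. Lemma \ref{lem:upper} is elementary, and Proposition \ref{prop:lower} contains the main construction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is contained in Lemma \ref{lem:upper}. If $\la\alpha,z\ra$ were negative, Proposition \ref{prop:lower} would give $\mu(z)=0$, contradicting Lemma \ref{lem:upper}. So $\la\alpha,z\ra\geqslant0$, and Proposition \ref{prop:lower} gives the lower bound.
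\end{proof}

\begin{lemma}\label{lem:upper}
We have $|\la\alpha,z\ra|\leqslant16\,\mu(z)$.
\end{lemma}
\begin{proof}
Let $W$ be effective with $\pi_J[W]=z$, and let $w$ be the component of weight $3$ of $[W]$. Since $T\circ\pi_J=T$, we have $T_*[W]=-\alpha$. By Proposition \ref{prop:comparison},
\[h(W\times W;T)=-\la\Pi_J\alpha,w\ra=-\la\alpha,\pi_Jw\ra=-\la\alpha,z\ra.\]
For $|v|=1$, put $f(v)=h(W\times W;\Theta(v,1)^3)$. We have $\Theta(v,1)+\Theta(v,-1)=2(\Theta_{11}+\Theta_{22})$. So (H2) and (H3) give
\[0\leqslant f(v)\leqslant48\deg_JW\cdot\hat h_J(W).\]
The Fourier coefficients of $f$ obey the same bound in absolute value. The sum of those of index $3$ and $-3$ is $6\,h(W\times W;T)$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:lower}
We have $\mu(z)\leqslant10^3\max(\la\alpha,z\ra,0)$.
\end{prop}
\begin{proof}
Both sides are homogeneous of degree $2$. After multiplying $z$ by a small positive number, we may thus choose effective cycles as in \eqref{eq:W}. We use the notation of Sections \ref{sec:gas} and \ref{sec:kunneth}, and we put $u=\max(u_1,u_2)$ and $\tau^-=\max(-\tau,0)$. These numbers do not depend on $N$.

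\medskip\noindent\emph{Step 1: the nef classes.}
Let $k:\Omega\to\{0,1,2\}$ be a function with $\sum_xk_x=3n-2$ for some integer $n\geqslant1$. Let $X$ be its support, and let $R_k$ be the corresponding cycle on $A^{X^+}$. Choose $c_x\in\bC$ for $x\in X$, and define $\gamma$, by
\[c_x^3=\prod_{y\in X\setminus\{x\}}(x-y)^{-k_y},\qquad\gamma=\prod_{\{x,y\}\subset X}|x-y|^{\frac23k_xk_y}.\]
For $0\leqslant l<n$, define $v_l\in\bC^{X^+}$ by $v_l(x)=c_xx^l$ for $x\in X$. Put $v_l(\infty)=1$ if $l=n-1$, and $v_l(\infty)=0$ otherwise. Then
\[Q_k=\gamma\prod_{l=0}^{n-1}\tfrac16\Theta(v_l)^3\]
is a positive multiple of a product of $3n$ nef classes. As $R_k$ has dimension $3n-2+g$, we can define
\[\zeta_k=\pr_{\infty*}\big([R_k]\cdot Q_k\,\omega_\infty\big)\in\CH_1(A),\qquad H_k=h\big(R_k;Q_k\Theta_{\infty\infty}^2\,\omega_\infty\big).\]

\medskip\noindent\emph{Step 2: the coefficients of $Q_k$.}
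For an ordered $n$-element subset $S=(s_0,\dots,s_{n-1})$ of $X^+$, put $D(S)=\det(v_l(s_m))_{l,m}$. In cohomology,
\begin{equation}\label{eq:expand}
Q_k=\gamma\prod_{a=1}^3\ \sum_{S,S'}D(S)\overline{D(S')}\prod_{l=0}^{n-1}p^a_{s_l}q^a_{s'_l},
\end{equation}
where each subset is taken with one arbitrary order. For $U\subset X^+$, put
\[d(U)=\prod_{\{x,y\}\subset U\cap X}|x-y|\ \prod_{x\in U\cap X}|c_x|.\]
Vandermonde's formula gives $|D(S)|=d(S)$. It also gives the following two identities, where $|U|=n-1$, the points $x,y\in X$ are not in $U$, and $\infty\notin U$ in the second one:
\begin{align}
D(U,x)\overline{D(U,y)}&=d(U)^2\,c_x\overline{c_y}\prod_{w\in U\cap X}(x-w)\overline{(y-w)},\label{eq:Dxy}\\
D(U,x)\overline{D(U,\infty)}&=d(U)^2\,c_x\prod_{w\in U}(x-w).\label{eq:Dxinf}
\end{align}

Let $I$ be a colouring. Put $U_a=\{x\in X^+\mid a\in I_x\}$, and $\delta_x=|I_x|-k_x$ for $x\in X$. Let $\lambda$ be the configuration with $\lambda_x=\lambda(I_x)$ on $X$ and $\lambda_x=0$ elsewhere. The exponent of $|x-y|$ in $\gamma\prod_ad(U_a)^2$ is
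\[\tfrac23k_xk_y+2|I_x\cap I_y|-\tfrac23\big(|I_x|k_y+|I_y|k_x\big)=2\lambda_x\cdot\lambda_y+\tfrac23\delta_x\delta_y.\]
Therefore
\begin{equation}\label{eq:energy}
\gamma\prod_ad(U_a)^2=E(\lambda)\prod_{\{x,y\}\subset X}|x-y|^{\frac23\delta_x\delta_y}.
\end{equation}

Consider a monomial of degree $6n$ of the form $\xi^I$ or $T_{xy}\xi^I$. By \eqref{eq:expand}, its coefficient vanishes unless the three sets $U_a$ have the same size. This condition is equivalent to
\begin{equation}\label{eq:balance}
\sum_{x\in X}\lambda_x=-\lambda(I_\infty).
\end{equation}
Assume that it holds. Then we have the following formulas.
\begin{itemize}
\item[(a)] If at most one $\delta_x$ is nonzero, then $Q_k[\xi^I]=E(\lambda)$.
\item[(b)] Let $x\neq y$ be in $X$, with $k_x=k_y=1$ and $I_x=I_y=\emptyset$. If $\delta$ vanishes elsewhere, then
\[Q_k[T_{xy}\xi^I]=-|x-y|^{-4/3}E(\lambda).\]
\item[(c)] Let $x\in X$, with $k_x=1$ and $I_x=I_\infty=\emptyset$. If $\delta$ vanishes elsewhere, then
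\[Q_k[T_{x\infty}\xi^I]=Q_k[T_{\infty x}\xi^I]=E(\lambda).\]
\end{itemize}
Formula (a) is \eqref{eq:energy}. For (b), multiply the identities \eqref{eq:Dxy} for $U_1,U_2,U_3$. Each $w\in X\setminus\{x,y\}$ lies in exactly $k_w$ of these sets. So the factor which multiplies $\prod_ad(U_a)^2$ does not depend on the colouring. By the choice of the $c_x$, it equals
\[c_x^3\prod_{w\neq x,y}(x-w)^{k_w}\cdot\overline{c_y^3\prod_{w\neq x,y}(y-w)^{k_w}}=\frac1{(x-y)\overline{(y-x)}}=-|x-y|^{-2}.\]
Formula \eqref{eq:energy} contributes $E(\lambda)|x-y|^{2/3}$, which gives (b). For (c), the same computation with \eqref{eq:Dxinf} gives the factor $1$.

\medskip\noindent\emph{Step 3: the determinant component of $\zeta_k$.}
Expand $[R_k]$ using \eqref{eq:W}. The term in which $z$ occurs at exactly $r$ given points contributes $\Gamma_*(z^{\times r})$ to $\zeta_k$. Here $\Gamma$ is the distinguished correspondence from $A^r$ to $A$ obtained by integrating $Q_k\omega_\infty$ against $\ell_{k_w}$ at the other points $w\in X$.

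The correspondence $\Gamma$ sends homological degree $3r$ to homological degree $r+2$. The projector $\pi_J$ is supported in homological degree $3$. So $\pi_J\circ\Gamma\circ\pi_J^{\otimes r}=0$ unless $r=1$. Suppose that $r=1$, with $z$ at the point $x$. Then only the multiples of $T_{x\infty}\omega_\infty$ and $T_{\infty x}\omega_\infty$ in $\Gamma$ contribute to $\pi_J\circ\Gamma\circ\pi_J$. The sum of these two correspondences is $-\pi_J$. By (c),
\begin{equation}\label{eq:signal}
\pi_J\zeta_k=-\Big(\sum_{x:\,k_x=1}\ \sum_IE(\lambda)\Big)z,
\end{equation}
where $I$ runs over the colourings in (c) which satisfy \eqref{eq:balance}.

\medskip\noindent\emph{Step 4: summation over $k$.}
Put $\zeta=\sum_kt^{|X|}\zeta_k$ and $H=\sum_kt^{|X|}H_k$, the sums being over all the functions $k$ of Step 1. A configuration determines the sets $I_x$, if we know at which points they have three elements. In each case below, \eqref{eq:balance} forces $\sum k_x\equiv1\pmod3$. So the sums over $k$ and $I$ can be rewritten as sums over configurations.

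In \eqref{eq:signal}, the triples $(k,x,I)$ correspond bijectively to the pairs $(x,\lambda)$ with $\lambda_x=0$ and total charge $0$. For these, $|X|=|\lambda|+1$. By Proposition \ref{prop:gas},
\begin{equation}\label{eq:s}
\pi_J\zeta=-sz,\qquad s=t\sum_{x\in\Omega}\Xi_0^x\ \geqslant\ \frac{N^2}{30}\,\Xi_0.
\end{equation}

The degree $\deg_J\zeta_k$ is the sum of the $Q_k[\xi^I]$ with $\delta=0$ and $|I_\infty|=2$. There are three choices for $I_\infty$. So (a) and Proposition \ref{prop:gas} give
\begin{equation}\label{eq:d}
\deg_J\zeta\leqslant3\,(2N)^{2/3}\,\Xi_0.
\end{equation}

To compute $H_k$, apply Proposition \ref{prop:kunneth} to $Q_k\Theta_{\infty\infty}^2$. The factor $\Theta_{\infty\infty}^2$ selects the monomials of $Q_k$ with $|I_\infty|=1$, and multiplies their coefficients by $2$. In the first sum of Proposition \ref{prop:kunneth}, each pair $(x,\lambda)$ arises from at most one pair $(k,I)$, and $|X|\geqslant|\lambda|$. In the second sum, each triple $(x,y,\lambda)$ arises at most once, and $|X|=|\lambda|+2$. Hence (a), (b) and Proposition \ref{prop:gas} give
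\[H\leqslant6\,(2N)^{2/3}\,\Xi_0\Big(uN^2+t^2\tau^-\sum_{x\neq y}|x-y|^{-4/3}\Big).\]
For a fixed $x$, we have $\sum_{y\neq x}|x-y|^{-4/3}\leqslant\sum_{r=1}^N8r^{-1/3}\leqslant12N^{2/3}$. Thus
\begin{equation}\label{eq:H}
H\leqslant6\,(2N)^{2/3}\,\Xi_0\big(uN^2+\tfrac3{100}\,\tau^-N^{8/3}\big).
\end{equation}

\medskip\noindent\emph{Step 5: effective cycles.}
We keep $N$ fixed. Add $\varepsilon$ times a fixed ample class to each nef factor of each $Q_k\omega_\infty$. Apply Lemma \ref{lem:cutting}, push forward by $\pr_\infty$, and sum over $k$ with the weights $t^{|X|}$. We obtain an effective $1$-cycle $W_\varepsilon$ on $A$ with $\hat h_J(W_\varepsilon)\leqslant H+O(\varepsilon)$. Its class is a polynomial in $\varepsilon$ with constant term $\zeta$. Write
\[\pi_J[W_\varepsilon]=-sz+\sum_{j\geqslant1}\varepsilon^jz_j.\]
Choose effective cycles $Y_j$ with $\pi_J[Y_j]=-z_j$. Then $W_\varepsilon+\sum_j\varepsilon^jY_j$ is effective, and its determinant component is exactly $-sz$. Letting $\varepsilon$ tend to $0$, we get $s^2\mu(z)\leqslant H\deg_J\zeta$.

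By \eqref{eq:s}, \eqref{eq:d} and \eqref{eq:H}, and since $18\cdot900\cdot2^{4/3}<41000$,
\[\mu(z)\leqslant41000\,\big(uN^{-2/3}+\tfrac3{100}\,\tau^-\big).\]
We now let $N$ tend to infinity. This gives $\mu(z)\leqslant1230\,\tau^-=615\max(\la\alpha,z\ra,0)$.
\end{proof}

\begin{remark}\label{rem:limit}
For a block of rank $2k+1$, the computation of Step 2 gives the kernel $|x-y|^{-2k(k+1)/(2k+1)}$. For $k\geqslant2$ this kernel is summable over the plane, so the height of the initial cycle no longer disappears. If there is no complex structure $J$, the points must be taken on the real line, where $|x-y|^{-4/3}$ is already summable. The remaining cases of Conjecture \ref{conj} thus require a further idea.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Agu} T. Agugliaro, \emph{Standard conjecture of Hodge type for powers of abelian varieties}, arXiv preprint, October 2025.
\bibitem{Anc} G. Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. 223 (2021).
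\bibitem{Bea} A. Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. 273 (1986).
\bibitem{Bei} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).
\bibitem{Blo} S. Bloch, \emph{Height pairings for algebraic cycles}, J. Pure Appl. Algebra 34 (1984).
\bibitem{BGS} J.-B. Bost, H. Gillet, C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994).
\bibitem{CLT} A. Chambert-Loir, A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).
\bibitem{DEP} C. De Concini, D. Eisenbud, C. Procesi, \emph{Young diagrams and determinantal varieties}, Invent. Math. 56 (1980).
\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem{Fal} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).
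\bibitem{Fro} J. Fr\"ohlich, \emph{Classical and quantum statistical mechanics in one and two dimensions: two-component Yukawa and Coulomb systems}, Comm. Math. Phys. 47 (1976).
\bibitem{GZ} Z. Gao, S.-W. Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, preprint, 2024.
\bibitem{GS92} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem{GS94} H. Gillet, C. Soul\'e, \emph{Arithmetic analogs of the standard conjectures}, in Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).
\bibitem{GM} S. M. Girvin, A. H. MacDonald, \emph{Off-diagonal long-range order, oblique confinement, and the fractional quantum Hall effect}, Phys. Rev. Lett. 58 (1987).
\bibitem{Gu} K. Gu, \emph{The Beilinson--Bloch heights of generalized Ceresa cycles}, arXiv:2609.33223.
\bibitem{Hal} F. D. M. Haldane, \emph{Exact Jastrow--Gutzwiller resonating-valence-bond ground state of the spin-$1/2$ antiferromagnetic Heisenberg chain with $1/r^2$ exchange}, Phys. Rev. Lett. 60 (1988).
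\bibitem{Hri} P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).
\bibitem{Kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).
\bibitem{Kun93} K. K\"unnemann, \emph{A Lefschetz decomposition for Chow motives of abelian schemes}, Invent. Math. 113 (1993).
\bibitem{Kun94} K. K\"unnemann, \emph{Arakelov Chow groups of abelian schemes, arithmetic Fourier transform, and analogues of the standard conjectures of Lefschetz type}, Math. Ann. 300 (1994).
\bibitem{Kun98} K. K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. 95 (1998).
\bibitem{Kun01} K. K\"unnemann, \emph{Height pairings for algebraic cycles on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem{Mil} J. S. Milne, \emph{Polarizations and Grothendieck's standard conjectures}, Ann. of Math. 155 (2002).
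\bibitem{Mor} A. Moriwaki, \emph{Hodge index theorem for arithmetic cycles of codimension one}, Math. Res. Lett. 3 (1996).
\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, github.com/openai/math, 2026.
\bibitem{OS} P. O'Sullivan, \emph{Algebraic cycles on an abelian variety}, J. Reine Angew. Math. 654 (2011).
\bibitem{RG} M. Raynaud, L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).
\bibitem{Sha} B. S. Shastry, \emph{Exact solution of an $S=1/2$ Heisenberg antiferromagnetic chain with long-ranged interactions}, Phys. Rev. Lett. 60 (1988).
\bibitem{Zh95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).
\bibitem{Zh10} S.-W. Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010).
\bibitem{Zh20} S.-W. Zhang, \emph{Standard conjectures and height pairings}, arXiv:2009.07089.
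\end{thebibliography}

\end{document}
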